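\documentclass[leqno,12pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Claim}{Claim}[Theorem]
\newtheorem*{TheoremA}{Theorem A}
\newtheorem*{TheoremB}{Theorem B}
\newtheorem*{TheoremC}{Theorem C}
\newtheorem*{IntroCor}{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\FF}{\mathcal{F}}
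\newcommand{\Kb}{\overline{K}}
\newcommand{\Qb}{\overline{\QQ}}
\newcommand{\Bb}{\overline{B}}
\newcommand{\adeg}{\widehat{\operatorname{deg}}}
\newcommand{\trdeg}{\operatorname{tr.deg}}
\newcommand{\trop}{\operatorname{trop}}
\newcommand{\hF}{h_{\mathrm{Fal}}}

\begin{document}

\title[The Lang--Silverman inequality over a finitely generated field]%
{The Lang--Silverman inequality \\ for canonical arithmetic heights \\ over a finitely generated field}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{canonical height, abelian variety, finitely generated field, Lang--Silverman conjecture, Szpiro's inequality}
\subjclass[2020]{Primary 11G50, 14G40; Secondary 11G10, 14K15}
\maketitle

\section*{Introduction}
In \cite{MoArht} and \cite{MoCan}, A. Moriwaki constructed canonical arithmetic heights for the points and the subvarieties of an abelian variety over a finitely generated field. He showed that they vanish only on torsion translates of abelian subvarieties. Here we ask how large they are otherwise. For points over a number field, Lang \cite{Lang} and Silverman \cite{Sil} conjectured a lower bound proportional to the height of the abelian variety. We prove this bound for Moriwaki's heights whenever no nonzero quotient of the abelian variety, together with the image of the point, is defined over a number field.

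Fix a field $K$, finitely generated over $\QQ$, with $d=\trdeg_{\QQ}(K)\geq 1$. Fix also a big polarization $\Bb=(B;\overline{H}_1,\ldots,\overline{H}_d)$. Thus $B$ is a normal projective arithmetic variety with function field $K$, and the $\overline{H}_i$ are nef and big $C^\infty$-hermitian line bundles. Let $A$ be an abelian variety over a finite extension $K'$ of $K$, with a symmetric ample line bundle $L$. The polarization $\Bb$ determines the canonical height $\hat h_L$, the stable Faltings height $\hF(A)$, and the conductor $N(A/K')$. The last is the sum of the normalized heights of the prime divisors, horizontal or vertical, of bad reduction (cf. \S\ref{sec:prelim}).

We say that a subset $\Sigma$ of $A(\Kb)$ \emph{strongly generates} $A$ if there is no surjective homomorphism $\phi:A_{\Kb}\to A'$ with $A'\neq0$ having one of the following properties.
\begin{enumerate}
\item[(a)] $\phi(\Sigma)$ consists of torsion points.
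\item[(b)] $A'=A_0\otimes_{\Qb}\Kb$ for an abelian variety $A_0$ over $\Qb$, and $\phi(\Sigma)\subseteq A_0(\Qb)$.
\end{enumerate}
For a single point $P$, the absence of (a) is the usual hypothesis that $\ZZ P$ is Zariski dense. Case (b) cannot occur if $A_{\Kb}$ has no nonzero isogeny factor defined over $\Qb$.

\begin{TheoremA}[cf. Theorem~\ref{thm:LS}]
For all $g,D\geq1$ there is $c=c(K,\Bb,g,D)>0$ with the following property. Let $[K':K]\leq D$, let $A$ be a $g$-dimensional abelian variety over $K'$, and let $L$ be a symmetric ample line bundle on $A$. If $P\in A(K')$ strongly generates $A$, then
\[
\hat h_L(P)\geq c\max\{1,\ \hF(A),\ N(A/K')\}.
\]
\end{TheoremA}

For $g=1$ this includes Lang's inequality for all elliptic curves over $K$ with transcendental $j$-invariant. If quotients of type (b) were allowed, Theorem A would contain the Lang--Silverman conjecture over number fields. We do not prove that conjecture.

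Northcott's theorem now becomes uniform in the abelian variety.

\begin{IntroCor}[cf. Corollary~\ref{cor:finite}]
For given $g$, $D$ and $R$, the triples $(A,L,P)$ of Theorem A with $\hat h_L(P)\leq R$ form finitely many isomorphism classes over $\Kb$.
\end{IntroCor}

Together with the gap principle of Gao, Ge and K\"uhne \cite{GGK}, Theorem A gives a quantitative form of the main theorem of \cite{MoCan}.

\begin{TheoremB}[cf. Theorem~\ref{thm:subvar}]
Let $K'$, $A$ and $L$ be as in Theorem A. Let $X$ be a geometrically integral subvariety of $A$ with finite stabilizer and $\deg_L X\leq\delta$. If $X(\Kb)$ strongly generates $A$, then
\[
\hat h_L(X)\geq c\max\{1,\hF(A)\},\qquad c=c(K,\Bb,g,D,\delta)>0.
\]
\end{TheoremB}

For the \emph{geometric} heights of a function field of characteristic zero, the Lang--Silverman inequality is due to Hindry and Silverman \cite{HS} when $g=1$, and to Looper and Yap \cite{LY} in general. Gao and Gu \cite{GG} made it explicit. They also deduced the semistable number field case from a generalized Szpiro conjecture; see \cite{David} for earlier partial results. Geometric heights do not see the size of the coefficients. For the point $(0,n)$ of $y^2=x^3+tx+n^2$ over $\QQ(t)$, where $n\geq 2$ is an integer, the geometric inequality bounds the arithmetic height below by a constant, while Theorem A gives $c\log n$.

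The function field proofs in \cite{LY} and \cite{GG} rest on Deligne's Arakelov inequality \cite{DeFin}. Its arithmetic analogue for all abelian varieties over $K$ contains Szpiro's conjecture over number fields, so it is not available. Our main new ingredient is that a strongly generating point forces an inequality of this kind.

\begin{TheoremC}[cf. Theorem~\ref{thm:szpiro} and Corollary~\ref{cor:szpiro}]
There is $C=C(K,\Bb,g)$ such that every triple $(A,L,P)$ over $K$ as in Theorem A satisfies
\[
\hF(A)\leq C\left(N(A/K)+\log(2+\hat h_L(P))\right).
\]
\end{TheoremC}

To prove it, we differentiate the Hodge filtration of the $1$-motive attached to $P$. The theorem of the kernel of Manin and Chai \cite{Chai} shows that no part of the filtration is horizontal. An arithmetic form of Nevanlinna's lemma on the logarithmic derivative bounds the derivatives.

The other half of the proof bounds the conductor from above. It follows the strategy of \cite{HS} and \cite{LY}, and uses bases of the type introduced by Looper \cite{Looper}. The uniformity in $K'$ comes from an estimate for congruences between conjugate moduli points. The uniformity in $L$ comes from Zarhin's trick, as it does in \cite{LY} and \cite{GG}.

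\section{Preliminaries}\label{sec:prelim}
We keep $K$ and $\Bb$ fixed and omit $\Bb$ from the notation. Heights do not change under a birational modification of $B$, so we assume that $B_{\QQ}$ is smooth. The letter $C$ denotes positive constants which may change from line to line. They depend on $K$, on $\Bb$ and on the data fixed in each statement, but not on the variable point or on its field $K'$.

\medskip
$\bullet$ {\bf places}:
Let $K'/K$ be finite, and let $B'$ be the normalization of $B$ in $K'$. A \emph{finite place} of $K'$ is a prime divisor $w$ of $B'$. If $e_w$ is its ramification index over $K$, we set
\[
|f|_w=e^{-\operatorname{ord}_w(f)/e_w},\qquad
\nu(w)=\frac{e_w}{[K':K]}\,\adeg(\overline H_1\cdots\overline H_d|_w)\geq0.
\]
An \emph{infinite place} is an embedding $K'\to\CC$. These form a subset of full measure of $B'(\CC)$, on which we put $\nu=c_1(\overline H_1)\cdots c_1(\overline H_d)/[K':K]$. Their total mass $\nu_\infty>0$ does not depend on $K'$. The product formula $\int\log|f|_w\,d\nu=0$ holds, and the height of $z\in\PP^n(K')$ is
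\[
h(z)=\int\log\max_i|z_i|_w\,d\nu
\]
(cf. \cite[\S3.2]{MoArht}). If $w$ lies over a finite place $v$ of $K$, then $\nu(v)\leq[K':K]\,\nu(w)$. The finite places dividing a fixed nonzero integer have bounded total mass. We write $\CC_w$ for a completed algebraic closure at $w$. The word ``unramified'' includes separability of the residue field extension.

\medskip
$\bullet$ {\bf heights}:
For a quasi-projective $\QQ$-scheme $T$, we fix an immersion in a projective space and put $h_T=1+h\geq1$. A function $w\mapsto c_w$ is \emph{negligible} if it is a constant at the infinite places and equals $-\log|m|_w$ at the finite ones, for a fixed integer $m\geq 1$. Weil's height machine (cf. \cite[Chapter 2]{BG}) holds up to negligible functions. We use it as follows.
\begin{enumerate}
\item[(H1)] If $\phi:T\to T'$ is a morphism, then $h_{T'}\circ\phi\leq C h_T$.
\item[(H2)] We norm each vector bundle on a projective $\QQ$-variety by means of a model over $\ZZ$ and a hermitian metric. The logarithm of the norm of a morphism of bundles is bounded above by a negligible function. For a subquotient $W$ of the fiber at a $K'$-point, we put
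\[
\adeg(W)=-\int\log\|\xi\|_w\,d\nu,\qquad 0\neq\xi\in\det W.
\]
This is additive in exact sequences. For a line bundle it is a Weil height.
\item[(H3)] Points of bounded degree over $K$ and bounded height are finite in number, and only torsion points have canonical height zero \cite[Theorem 4.3 and Proposition 3.4.1]{MoArht}.
\end{enumerate}

\medskip
$\bullet$ {\bf Faltings height and conductor}:
Let $A$ be an abelian variety over $K'$. Then $N(A/K')$ is the total mass of the finite places at which $A$ has bad reduction. To define $\hF(A)$, enlarge $K'$ so that $A$ is semistable at all finite places. For a nonzero invariant form $\alpha$ of top degree, put
\[
\hF(A)=-\int\log\|\alpha\|_w\,d\nu.
\]
The norm is given by the N\'eron model at finite places, and by $\|\alpha\|_w^2=|\int_{A_w(\CC)}\alpha\wedge\bar\alpha|$ at infinite places. This height is additive in products. An isogeny of degree $m$ increases it by at most $\frac12\nu_\infty\log m$. Moreover, $\hF(A^\vee)=\hF(A)$ (cf. \cite{MoMod} and \cite[\S2.1]{Ray}).

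\medskip
The next two lemmas are arithmetic versions of the lemma on the logarithmic derivative and of the tautological inequality of McQuillan \cite{McQ}.

\begin{Lemma}\label{lem:logder}
Fix a derivation $\partial$ of $K$ and an integer $D$. There is a finite set $S_0$ of finite places of $K$ such that the following hold for every Galois extension $K'/K$ of degree at most $D$ and every $f\in K'^{\times}$.
\begin{enumerate}
\item $|\partial f|_w\leq C|f|_w$ at every finite place $w$. If $w$ is unramified and not above $S_0$, then $\partial\OO_w\subseteq\OO_w$.
\item $\displaystyle\int_{w\mid\infty}\log^+|\partial f/f|_w\,d\nu\leq C\log(2+h(f))$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(1) Let $S_0$ be the finite set of poles of $\partial$ on $B$. The second assertion holds because derivations extend to \'etale algebras. For the same reason, $|\partial a|_w\leq C$ for the integers $a$ of the inertia field of any $w$. The inertia group is solvable, so we can pass from this field to $K'$ by extensions of prime degree.

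Let $\OO\subset\OO'$ be the valuation rings of one such step, of degree $\ell$, and let $\pi$ be a uniformizer of $\OO$. Either the ramification index or the residue degree is $\ell$. Hence $\OO'=\OO[\theta]$ for some $\theta$, say with minimal polynomial $F$. The element $(\ell\pi)^{-1}$ has non-integral trace, so it is not in the inverse different $F'(\theta)^{-1}\OO'$. Thus $|F'(\theta)|_w>|\ell\pi|_w$. Differentiating $F(\theta)=0$, we see that a bound $R$ for $|\partial a|_w$ on $\OO$ gives the bound $R/|\ell\pi|_w\leq CR$ on $\OO'$. Therefore $|\partial a|_w\leq C$ on $\OO_w$. Writing $f$ as a unit times a power of a uniformizer, we get (1).

(2) We may assume $\partial\neq 0$. Let $\overline H$ be an ample hermitian line bundle on $B$. Let $\omega$ be a K\"ahler form on $B(\CC)$ in the class of $H$. Let $\delta(f)$ be the $H$-degree of the polar divisor of $f$ on $B'_{\QQ}$, divided by $[K':K]$.

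We first check that $\delta(f)\leq C(1+h(f))$. Let $\overline\OO$ be the trivial bundle with $\|1\|=e^{-1}$. By bigness there is $n$ such that $n\overline H_i-\overline H$ and $n\overline H_d-\overline\OO$ are $\QQ$-effective. On a model of $K'$ resolving $f$, the pullback $\overline M$ of $\OO_{\PP^1}(1)$ with the Fubini--Study metric is nef. By \cite[Proposition 1.1]{MoCan},
\[
[K':K]\,\delta(f)=\adeg(\overline M\cdot\overline H^{d-1}\cdot\overline\OO)\leq n^d\,\adeg(\overline M\cdot\overline H_1\cdots\overline H_d).
\]
The right side is at most $n^d[K':K](h(f)+C)$, as required.

Now set
\[
\rho=\frac{\sqrt{-1}\,dz\wedge d\bar z}{|z|^2(1+\log^2|z|)},\qquad
G=\frac{|\partial f/f|^2}{\|\partial\|_\omega^2\,(1+\log^2|f|)}.
\]
Then $\rho$ has finite mass on $\PP^1(\CC)$, and $G\,\omega^d\leq Cf^*\rho\wedge\omega^{d-1}$. Also $c_1(\overline H_1)\cdots c_1(\overline H_d)\leq C\omega^d$. Integration along the fibers of $f$ gives $\int G\,d\nu\leq C\delta(f)$. Finally,
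\[
\log^+|\partial f/f|\leq\tfrac12\log(1+G)+\log^+\|\partial\|_\omega+\log\bigl(1+\bigl|\log|f|\bigr|\bigr).
\]
The middle term is integrable on $B(\CC)$, and $\int\bigl|\log|f|\bigr|\,d\nu\leq2h(f)$. So (2) follows from the concavity of the logarithm.
\end{proof}

\begin{Lemma}\label{lem:taut}
Fix $\partial$ and $D$ as above. Let $Y$ be a smooth projective $\QQ$-scheme with a fixed projective model over $\ZZ$, and let $\Delta$ be a simple normal crossing divisor on $Y$. Let $K'/K$ be Galois of degree at most $D$, and let $y\in(Y\setminus\Delta)(K')$. Let $S$ be a finite set of finite places of $K$. Assume that, at each finite place not above $S$, the extension $K'/K$ is unramified and $y$ does not reduce into the closure of $\Delta$. Then the vector $\partial y\in T_Y(-\log\Delta)_y$ satisfies
\[
\int\log^+\|\partial y\|_w\,d\nu\leq C\bigl(\nu(S)+\log(1+h_Y(y))\bigr).
\]
\end{Lemma}

\begin{proof}
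Cover $Y$ by finitely many affine open sets $U_j$, with affine coordinates $z_{jk}$, on which the components of $\Delta$ have equations $t_{jl}$. There is a negligible $c_w$ such that, for each $y$ and $w$, some $j$ satisfies $y\in U_j$ and $\log|z_{jk}(y)|_w\leq c_w$ for all $k$. The forms $dz_{jk}$ and $dt_{jl}/t_{jl}$ generate $\Omega^1_Y(\log\Delta)$ on $U_j$. Hence, for another negligible $c'_w$,
\[
\log^+\|\partial y\|_w\leq c'_w+\log^+\max_{k,l}\left\{|\partial z_{jk}(y)|_w,\ \left|\frac{\partial t_{jl}(y)}{t_{jl}(y)}\right|_w\right\}.
\]
Suppose that $w$ is finite and lies neither above $S$ nor above a certain fixed finite set. Then the $z_{jk}(y)$ are integral and the $t_{jl}(y)$ are units. So the right side vanishes by Lemma~\ref{lem:logder}~(1). By the same lemma it is at most $C$ at the other finite places. At the infinite places we apply Lemma~\ref{lem:logder}~(2) to all the nonzero values $z_{jk}(y)$ and $t_{jl}(y)$. Their heights are at most $Ch_Y(y)$ by (H1).
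\end{proof}

\section{Contracting places}
\subsection{An inequality for a determinant}\label{subsec:det}
Let $T$ be an integral quasi-projective $\QQ$-scheme, and $\GG\to T$ an abelian scheme of relative dimension $g\geq1$. Let $\LL$ be a symmetric rigidified line bundle on $\GG$. We assume that on each geometric fiber $\LL$ is the fourth power of an ample bundle. Then $\LL$ is relatively very ample and normally generated.

For $y\in T(K')$ and a place $w$, we give $\LL_y$ its canonical metric, for which $[2]^*\LL_y\simeq\LL_y^{4}$ is an isometry. We write $\|s\|_{\sup,w}$ for the supremum norm on $\GG_y(\CC_w)$.

\begin{Lemma}\label{lem:metric}
Assume that $T$ is affine and that $H^0(\GG,\LL)$ is a free $\OO(T)$-module with basis $s_0,\ldots,s_k$. Then for each $y\in T(K')$ there is a function $\gamma_w\geq0$ with $\int\gamma_w\,d\nu\leq Ch_T(y)$ and with the following properties.
\begin{enumerate}
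\item $\bigl|\log\max_i\|s_i(z)\|_w\bigr|\leq\gamma_w$ for all $z\in\GG_y(\CC_w)$.
\item Put $a=n_0=4g+1$ and $n_{j+1}=4n_j+a$. Then $H^0(\GG_y,\LL_y^{n_j})$ has a $K'$-basis of sections $s$ with $\log\|s\|_{\sup,w}\leq(j+1)a\gamma_w$ for all $w$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(1) We can write $[2]^*s_i=F_i(s_0,\ldots,s_k)$ with quartic forms $F_i$ over $\OO(T)$. These have no common zero on $\GG$. So there are relations $s_i^l=\sum_jG_{ij}(s)F_j(s)$, where the $G_{ij}$ are forms of degree $l-4$. Let $\gamma_w$ be the maximum of $\log^+|\cdot|_w$ on the values at $y$ of the coefficients of all these forms, increased by a suitable constant at the infinite places. Its integral is at most $Ch_T(y)$ by (H1). The function $u=\log\max_i\|s_i\|_w$ is bounded and satisfies $|u(2z)-4u(z)|\leq\gamma_w$. Hence $|u|\leq\gamma_w$.

(2) For $j=0$ we take monomials in the $s_i$. We have $H^i(\LL_y^{a-4i})=0$ for $1\leq i\leq g$. So $[2]_*\LL_y^a$ is $0$-regular with respect to $\LL_y$, in the sense of Castelnuovo and Mumford. Therefore the map
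\[
H^0(\LL_y^a)\otimes H^0(\LL_y^n)\to H^0(\LL_y^{4n+a}),\qquad s\otimes s'\mapsto s\cdot[2]^*s',
\]
is surjective. Since $[2]^*$ preserves supremum norms, (2) follows by induction.
\end{proof}

For $Q\in\GG_y(K')$, Tate's limit argument and Lemma~\ref{lem:metric}~(1) give
\begin{equation}\label{eq:NT}
\hat h_{\LL}(Q)=-\int\log\|\xi\|_w\,d\nu\qquad(0\neq\xi\in\LL_Q).
\end{equation}
They also give
\begin{equation}\label{eq:ST}
\bigl|\hat h_{\LL}(Q)-h(s_0(Q):\cdots:s_k(Q))\bigr|\leq Ch_T(y).
\end{equation}

\begin{Definition}
Let $\kappa>0$, and let $\Gamma$ be a subgroup of $\GG_y(K')$. A finite place $w$ is \emph{$\kappa$-contracting for $\Gamma$} if the following holds for every integer $n\geq1/\kappa$. There is a subspace $V$ of $H^0(\LL_y^n)\otimes\CC_w$, of at least half the total dimension, such that
\[
\|s(Q)\|_w\leq e^{-\kappa n}\|s\|_{\sup,w}\qquad\text{for all $s\in V$ and $Q\in\Gamma$.}
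\]
\end{Definition}

\begin{Proposition}\label{prop:det}
Let $\sigma_1,\ldots,\sigma_q$ be sections of $\GG\to T$ which generate a Zariski dense subgroup of the generic fiber. Let $\kappa,\epsilon>0$. Then there is a dense open set $U\subseteq T$ with the following property. If $y\in U(K')$, and $S$ is a finite set of places of $K'$ which are $\kappa$-contracting for the group generated by the $\sigma_i(y)$, then
\[
\nu(S)\leq\epsilon\,h_T(y)+C\sum_i\hat h_{\LL}(\sigma_i(y)).
\]
\end{Proposition}

\begin{proof}
Shrink $T$ so that Lemma~\ref{lem:metric} applies. Fix $n=n_j\geq1/\kappa$, and let $r$ be the rank of $H^0(\GG,\LL^n)$. By density there are integral combinations $\tau_1,\ldots,\tau_r$ of the $\sigma_i$ for which the evaluation map $H^0(\LL^n)\to\bigoplus_b\tau_b^*\LL^n$ is bijective at the generic point of $T$. Let $U$ be the open set where it is bijective.

For $y\in U(K')$, let $f_1,\ldots,f_r$ be a basis as in Lemma~\ref{lem:metric}~(2). Put $Q_b=\tau_b(y)$ and
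\[
\Xi=\det\bigl(f_i(Q_b)\bigr)\in\bigotimes_b\LL^n_{Q_b}.
\]
Then $\Xi\neq0$. At a finite place, $\log\|\Xi\|_w\leq r(j+1)a\gamma_w$. At an infinite place the same holds after adding $\log r!$.

For $w\in S$ this bound improves by $\kappa nr/2$. Indeed, let $0<\alpha<1$. Since the norm is ultrametric, $H^0(\LL_y^n)\otimes\CC_w$ has a basis $e_1,\ldots,e_r$ which contains a basis of $V$ and satisfies
\[
\Bigl\|\sum c_ie_i\Bigr\|_{\sup,w}\geq\alpha\max_i|c_i|_w\|e_i\|_{\sup,w}.
\]
Expanding the $f_i$ in this basis, we obtain
\[
\|\Xi\|_w\leq\alpha^{-r}e^{-\kappa nr/2}\prod_i\|f_i\|_{\sup,w}.
\]
Now let $\alpha$ tend to $1$.

By \eqref{eq:NT}, $\int\log\|\Xi\|_w\,d\nu=-n\sum_b\hat h_{\LL}(Q_b)$. Therefore
\[
\frac{\kappa}{2}\,\nu(S)\leq\frac{(j+1)a}{n}\int\gamma_w\,d\nu+\frac{\nu_\infty\log r}{n}+\frac1r\sum_b\hat h_{\LL}(Q_b).
\]
Here $n\geq4^j$ and $r=O(n^g)$. So the first two terms add up to at most $\kappa\epsilon h_T(y)/2$ if $j$ was chosen large enough. The last term is at most $C\sum_i\hat h_{\LL}(\sigma_i(y))$, because $\hat h_{\LL}$ is a semipositive quadratic form.
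\end{proof}

\subsection{Two sources of contracting places}
For a principally polarized abelian scheme $(Z,\lambda)$ with Poincar\'e bundle $\mathcal P$, we always take $\LL=(1,\lambda)^*\mathcal P^{\otimes2}$. It is symmetric and rigidified, and it represents $4\lambda$. In this subsection we assume $[K':K]\leq D$.

\begin{Lemma}\label{lem:toric}
Let $Z$ be a principally polarized abelian variety of dimension $g$ over $K'$, with semistable bad reduction at $w$. Suppose that finitely many sections $s_i$ of $\LL$ satisfy $\bigl|\log\max_i\|s_i\|_w\bigr|\leq\gamma$ on $Z(\CC_w)$. Then $w$ is $1/(8D)$-contracting for $mZ(K')$, where the integer $m\geq1$ depends only on $g$, $D$ and $\gamma$.
\end{Lemma}

\begin{proof}
We use Raynaud's uniformization and non-archimedean theta series (cf. \cite{BL} and \cite{dJS}). Over $\CC_w$ we have $Z^{\mathrm{an}}=E^{\mathrm{an}}/Y$. Here $E$ is an extension of a principally polarized abelian variety $Z_0$ with good reduction by a torus of dimension $t\geq1$. Let $\Lambda$ be the character group of the torus, and let $\trop:E(\CC_w)\to\operatorname{Hom}(\Lambda,\RR)$ be the valuation map. The principal polarization gives a scalar product which identifies $\operatorname{Hom}(\Lambda,\RR)$ with $\Lambda_{\RR}$, and $\trop(Y)$ with $\Lambda$.

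Put $l=4n$. A section $s$ of $\LL^n$ has a Fourier expansion $s=\sum_{\chi\in\Lambda}s_\chi$. Each $s_\chi$ is a section of an ample line bundle on $Z_0$ with $h^0=l^{g-t}$. For $u\in\trop(E(\CC_w))$ we have
\begin{align}
\sup_{\trop(z)=u}\log\|s(z)\|_w
&=\max_\chi\bigl(\log\|s_\chi\|_{\sup}-\langle\chi,u\rangle\bigr)-\frac l2|u|^2\notag\\
&=\max_\chi\left(a_\chi(s)-\frac{|\chi+lu|^2}{2l}\right),\label{eq:fourier}
\end{align}
where $a_\chi(s)=\log\|s_\chi\|_{\sup}+|\chi|^2/2l$. Such $u$ are dense in $\Lambda_{\RR}$. Hence $\log\|s\|_{\sup,w}=\sup_\chi a_\chi(s)$.

Apply \eqref{eq:fourier} to the $s_i$, with $l=4$. It shows that every point of $\Lambda_{\RR}$ is within distance $4\sqrt\gamma$ of $\Lambda$. So the covolume of $\Lambda$ is bounded. The points of $Y$, and all lifts of points of $Z(K')$, are rational over unramified extensions of $K'_w$. Their valuations therefore lie in
\[
\Lambda'=\{u\in\Lambda_{\RR}: e_w\langle u,\Lambda\rangle\subseteq\ZZ\}.
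\]
The index $[\Lambda':\Lambda]=e_w^t\operatorname{covol}(\Lambda)^2$ is bounded. Thus there is $m=m(g,D,\gamma)$ such that every $Q\in mZ(K')$ has a lift with $\trop=0$.

Let $\ell$ be the length of a shortest nonzero vector $\chi_0$ of $\Lambda$. Since $\Lambda\subseteq\Lambda'$, we have $\ell^2\geq1/D$. Let $I=\{\chi\in\Lambda:|\chi|<l\ell/4\}$. The sets $I$ and $I+(l/2)\chi_0$ map injectively to $\Lambda/l\Lambda$ and have disjoint images. So $\#I\leq l^t/2$. Hence
\[
V=\{s: s_\chi=0\text{ for all }\chi\in I\}
\]
has codimension at most $l^g/2=h^0(\LL^n)/2$. For $s\in V$ and $Q\in mZ(K')$, formula \eqref{eq:fourier} with $u=0$ gives
\[
\log\|s(Q)\|_w\leq\log\|s\|_{\sup,w}-l\ell^2/32\leq\log\|s\|_{\sup,w}-n/(8D).\qedhere
\]
\end{proof}

\begin{Lemma}\label{lem:good}
Let $Z'$ and $Z''$ be principally polarized abelian varieties over $K'$ with good reduction at $w$. Suppose that their polarized special fibers are identified with the same $\bar Z$. Let $G\subseteq Z'\times Z''$ be an abelian subvariety of dimension $k$, with projections $p'$ and $p''$. Give $G$ the line bundle $\LL_G=p'^*\LL\otimes p''^*\LL$. Let $\bar G$ be the special fiber of its N\'eron model. Assume that the homomorphism
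\[
\phi=\bar p'-\bar p'':\bar G\to\bar Z
\]
is nonzero. Then $w$ is $1/(12kD)$-contracting for $\{Q\in G(K'):\phi(\bar Q)=0\}$.
\end{Lemma}

\begin{proof}
Put $\psi=\bar p'+\bar p''$. Numerically $\phi^*\LL+\psi^*\LL\equiv2\LL_G$ on $\bar G$. So $3\LL_G-\phi^*\LL$ is ample, and it has a nonzero section $u$. Since $\LL$ is very ample on $\bar Z$, it has a section $\theta$ which vanishes at $0$ but not on all of $\phi(\bar G)$.

Lift $u\cdot\phi^*\theta$ to a section $f$ of $\LL_G^3$ on the N\'eron model. The canonical metric is the model metric, and $\bar G$ is geometrically integral. So multiplication by $f$ preserves supremum norms. Moreover $\|f(Q)\|_w\leq e^{-1/D}$ whenever $\phi(\bar Q)=0$.

For $n\geq12kD$, put $j=\lfloor n/6k\rfloor\geq n/12k$ and $V=f^jH^0(\LL_G^{n-3j})\otimes\CC_w$. Then $\dim V/h^0(\LL_G^n)=(1-3j/n)^k\geq1/2$. The required inequality holds on $V$ with the factor $e^{-j/D}$.
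\end{proof}

\section{An upper bound for the conductor}\label{sec:conductor}
Fix $g,q\geq1$. Let $\MM$ be the fine moduli scheme over $\ZZ[1/6]$ of principally polarized abelian varieties of dimension $g$ with a level $12$ structure. Let $\XX$ be the $q$-fold fiber power of the universal abelian scheme. A point $x\in\XX(\Kb)$ consists of a point $[Z]\in\MM(\Kb)$ and points $P_1,\ldots,P_q\in Z(\Kb)$. We set
\[
\eta(x)=h_{\MM}([Z])\geq1,\qquad\hat h(x)=\sum_i\hat h_{\LL}(P_i).
\]
By \eqref{eq:ST} on a finite affine cover of $\MM_{\QQ}$, together with (H1),
\begin{equation}\label{eq:hX}
h_{\XX}(x)\leq C(\eta(x)+\hat h(x)).
\end{equation}
We call $x$ \emph{generating} if the $P_i$ generate a Zariski dense subgroup of $Z$. We call it \emph{strongly generating} if they strongly generate $Z$.

Let $K_x$ be the Galois closure of $K(x)$ over $K$. Because of the level structure, $Z$ is semistable over $K_x$. Let $S(x)$ be the set of finite places $v\nmid6$ of $K$ which either ramify in $K_x$ or lie below a place of $K_x$ where $Z$ has bad reduction. We put $N(x)=\nu(S(x))$.

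\begin{Proposition}\label{prop:conductor}
Fix $D$ and $\epsilon>0$. Every generating $x\in\XX(\Kb)$ with $[K_x:K]\leq D$ satisfies
\[
N(x)\leq\epsilon\,\eta(x)+C(1+\hat h(x)).
\]
\end{Proposition}

\begin{proof}
We prove two claims. In both, $[K':K]\leq D$ and $\epsilon>0$ is arbitrary.

\begin{Claim}\label{claim:bad}
Let $x\in\XX(K')$ be generating. Then the places of bad reduction of $Z$ have total mass at most $\epsilon\,\eta(x)+C\hat h(x)$.
\end{Claim}

By noetherian induction, it is enough to take an integral locally closed subscheme $T$ of $\XX_{\QQ}$ and prove the claim for the points of some dense open subset of $T$. If the universal sections do not generate a dense subgroup of the generic fiber, then a dense open subset of $T$ has no generating points. So we assume that they do.

Shrink $T$ so that Lemma~\ref{lem:metric} applies, say with $\int\gamma_w\,d\nu\leq C_0h_T(x)$. Let $\epsilon'>0$. The places with $\gamma_w>C_0/\epsilon'$ have mass at most $\epsilon'h_T(x)$. By Lemma~\ref{lem:toric}, the other places of bad reduction are $1/(8D)$-contracting for the group generated by the $mP_i$, where $m$ does not depend on $x$. Proposition~\ref{prop:det} bounds their mass by $\epsilon'h_T(x)+C\hat h(x)$ on a dense open set. By \eqref{eq:hX}, the claim follows if $\epsilon'$ is small enough.

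\begin{Claim}\label{claim:congruence}
Let $x'\neq x''$ be generating points of $\XX(K')$. Then the places $w\nmid6$ at which $x'$ and $x''$ are integral and have the same reduction have total mass at most
\[
\epsilon\,(\eta(x')+\eta(x''))+C(1+\hat h(x')+\hat h(x'')).
\]
\end{Claim}

Again it is enough to treat a dense open subset of an integral locally closed $T\subseteq\XX_{\QQ}\times\XX_{\QQ}$. Consider the Zariski closure, in the generic fiber of $Z'\times Z''$, of the group generated by the $(P_i',P_i'')$. After shrinking $T$, its identity component extends to an abelian subscheme $\GG$. For some $m\geq1$, the $\sigma_i=m(P_i',P_i'')$ are sections of $\GG$, and they generate a dense subgroup of its generic fiber.

We may assume that $T$ contains a pair of generating points. Then both projections $p'$ and $p''$ of $\GG$ are surjective. If they are isogenies, we replace $m$ by a multiple divisible by their degrees. The places dividing $m$ have bounded mass, so we discard them.

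Let $y=(x',x'')\in T(K')$, and let $w\nmid6m$ be a place as in the claim. The homomorphism $\phi$ of Lemma~\ref{lem:good}, for $G=\GG_y$, kills the reductions of the $\sigma_i(y)$. We show that $\phi\neq0$.

Suppose that $\bar p'=\bar p''$. Since $(\bar p',\bar p'')$ has finite kernel, so does $\bar p'$. Hence $p'$ and $p''$ are isogenies of degrees dividing $m$. Reduction is injective on $m$-torsion, so $\ker p'=\ker p''$. As $G$ is a subvariety of $Z'\times Z''$, this common kernel is trivial. Thus $\iota=p''\circ p'^{-1}:Z'\to Z''$ is an isomorphism whose reduction is the identity. It respects the polarizations and the level structures, because reduction is injective on homomorphisms and on $12$-torsion. Finally, $\iota(P_i')-P_i''$ is killed by $m$ and reduces to $0$, so it is $0$. This gives $x'=x''$, a contradiction.

So Lemma~\ref{lem:good} applies at all these places. The claim now follows from Proposition~\ref{prop:det} and \eqref{eq:hX}.

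\medskip
To prove the proposition, take $K'=K_x$. Claim~\ref{claim:bad} bounds, up to the factor $D$, the mass of the $v\in S(x)$ below a place of bad reduction. Let $v$ be any other element of $S(x)$, and let $w\mid v$. All conjugates of $x$ are integral at $w$. The inertia group at $w$ is nontrivial, so it moves some conjugate $x'$ of $x$ to a conjugate $x''\neq x'$. These have the same reduction at $w$. There are at most $D^2$ such pairs, and conjugate points have the same heights. Claim~\ref{claim:congruence} therefore bounds the mass of these $v$.
\end{proof}

\section{A Szpiro type inequality}
We keep the notation of \S\ref{sec:conductor}. In this section we bound $N(x)$ from below.

\begin{Theorem}\label{thm:szpiro}
Fix $D$. Every strongly generating $x\in\XX(\Kb)$ with $[K_x:K]\leq D$ satisfies
\[
\eta(x)\leq C\left(N(x)+\log(2+\hat h(x))\right).
\]
\end{Theorem}

\subsection{The cohomology of the universal $1$-motive}
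Let $\HH$ be the dual of the de Rham realization of the $1$-motive $[\ZZ^q\to Z]$ over $\XX_{\QQ}$ given by $P_1,\ldots,P_q$ (cf. \cite[\S10.1]{DeHodge}). It has a Gauss--Manin connection $\nabla$ and a horizontal exact sequence
\[
0\to\OO^q\to\HH\to\HH^1_{\mathrm{dR}}(Z)\to0.
\]
The Hodge subbundle $\FF=F^1\HH$ maps isomorphically onto the bundle of invariant $1$-forms of $Z$. The corresponding variation of mixed Hodge structure is admissible (cf. \cite{Andre}).

Let $\overline\MM$ be a smooth projective toroidal compactification of $\MM_{\QQ}$, with Hodge bundle $\EE$. The bundle $\EE$ is nef \cite{Kaw}. A power of $\det\EE$ defines the map to the minimal compactification, which is an immersion on $\MM_{\QQ}$ \cite[Chapter V]{FC}.

Choose a smooth projective compactification $\overline\XX$ of $\XX_{\QQ}$ which maps to $\overline\MM$ and has simple normal crossing boundary $\Delta$. The local monodromies are unipotent. We extend $\HH$ to $\overline\XX$ by Deligne's canonical extension, so that $\nabla$ has logarithmic poles along $\Delta$. By admissibility \cite{Kash}, $\FF$ extends to a subbundle isomorphic to the pullback of $\EE$, and we have an exact sequence of vector bundles
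\begin{equation}\label{eq:quot}
0\to\OO^q\to\HH/\FF\to\EE^\vee\to0
\end{equation}
on $\overline\XX$. These extensions are unique, so they are defined over $\QQ$.

\begin{Lemma}\label{lem:slopes}
For $x\in\XX(K')$ we have the following.
\begin{enumerate}
\item $\adeg(\FF_x)\geq c_0\,\eta(x)-C$ for a constant $c_0>0$.
\item Fix $k$ and $\epsilon>0$. Then $\adeg(W)\leq\epsilon\,\eta(x)+C$ for every subspace $W$ of $(\HH_x/\FF_x)^{\oplus k}$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(1) follows from (H1) and the above property of $\det\EE$.

(2) Subspaces of a trivial bundle have degree at most $C$. By \eqref{eq:quot} and (H2), we may therefore assume that $W$ is a subspace of the fiber of $(\EE^\vee)^{\oplus k}$ at $[Z]$. Then $W$ is a point of a Grassmann bundle over $\overline\MM$, and $-\adeg(W)$ is its height for the Pl\"ucker line bundle. This line bundle is relatively ample, and it is nef because $\EE$ is. So it becomes ample after adding any positive rational multiple of an ample class of $\overline\MM$. Heights for ample classes are bounded below, which gives (2).
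\end{proof}

For $x\in\XX(K')$, each derivation $\partial$ of $K'$ acts on $\HH_x$ by $\nabla_\partial$. Fix a $K$-basis $\partial_1,\ldots,\partial_d$ of the derivations of $K$. The following is a form of the theorem of the kernel (cf. \cite{Chai}, \cite{Andre}, \cite{Ber}). We include a proof.

\begin{Lemma}\label{lem:kernel}
If $x\in\XX(K')$ is strongly generating, then no nonzero subspace of $\FF_x$ is stable under all the $\nabla_{\partial_i}$.
\end{Lemma}

\begin{proof}
Spread $x$ out over a smooth model of $K'$, and let $U$ be a connected component of its complexification. On $U$ we have an exact sequence of variations
\[
0\to\QQ^q\to\mathbb H\to\mathbb V\to0,
\]
where $\mathbb V$ is the first cohomology of $Z$. A stable subspace of $\FF_x$ gives a local subsystem $\mathbb W\subseteq\mathbb H_{\CC}$ with $\mathbb W\cap\CC^q=0$. So $\mathbb W$ embeds in $\mathbb V_{\CC}$, which is semisimple \cite[4.2.6]{DeHodge}.

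Let $\mathbb H_0$ be the largest constant subsystem of $\mathbb H$. Let $\mathbb V_1$ be the sum of the nontrivial irreducible subsystems of $\mathbb V$. Let $\mathbb H_1$ be the image of
\[
\operatorname{Hom}_{\pi_1(U)}(\mathbb V_1,\mathbb H)\otimes\mathbb V_1\to\mathbb H.
\]
Then $\mathbb W\subseteq(\mathbb H_0+\mathbb H_1)_{\CC}$ and $\mathbb H_1\cap\QQ^q=0$. By the theorem of the fixed part \cite{SZ}, both $\mathbb H_j$ are subvariations of mixed Hodge structure, and $\mathbb H_0$ is a constant variation. The image of $\mathbb H_j$ in $\mathbb V$ is the first cohomology of a quotient $Z_j$ of $Z$ \cite[4.4.3]{DeHodge}. Then $\mathbb H_j+\QQ^q$ is the variation attached to $[\ZZ^q\to Z_j]$. Its extension class at $u\in U$ is the tuple of the images of the $P_i(u)$ in $Z_{j,u}(\CC)\otimes\QQ$.

For $j=1$ the extension splits. So the images of the $P_i$ in $Z_1$ are torsion in every fiber, and hence are torsion sections. For $j=0$ the variation is constant. So, after an isogeny, $Z_0$ is constant and the images of the $P_i$ are constant sections. Abelian subvarieties and homomorphisms do not change under extensions of algebraically closed fields, so these quotients are defined over $\Kb$. In the case $j=0$, the constant data are isomorphic to their fiber at a $\Qb$-point of $U$, so they are defined over $\Qb$.

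Since $x$ is strongly generating, $Z_0=Z_1=0$. Thus $\mathbb W\subseteq\CC^q$, and $\mathbb W=0$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:szpiro}}
Take $K'=K_x$. Define subspaces of $\HH_x$ by $W_{-1}=\HH_x$, $W_0=\FF_x$ and
\[
W_{j+1}=\{\xi\in W_j:\nabla_{\partial_i}\xi\in W_j\text{ for all }i\}\qquad(j\geq0).
\]
By Lemma~\ref{lem:kernel} this sequence decreases strictly until it reaches $0$. So $W_g=0$. For $j\geq0$ the map
\[
\beta_j:W_j\to(\HH_x/W_j)^{\oplus d},\qquad\xi\mapsto(\nabla_{\partial_i}\xi)_i,
\]
is $K'$-linear. Its kernel is $W_{j+1}$, and its image lies in $(W_{j-1}/W_j)^{\oplus d}$. Put $b_j=\int\log^+\|\beta_j\|_w\,d\nu$.

Composing the maps induced by $\beta_j,\ldots,\beta_0$, we obtain an injection
\[
W_j/W_{j+1}\hookrightarrow(\HH_x/\FF_x)^{\oplus d^{j+1}}.
\]
Taking determinants and using Lemma~\ref{lem:slopes}~(2), we get, for every $\epsilon>0$,
\begin{equation}\label{eq:graded}
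\adeg(W_j/W_{j+1})\leq g(b_0+\cdots+b_j)+\epsilon\,\eta(x)+C_\epsilon.
\end{equation}
We now show by induction on $j<g$ that
\begin{equation}\label{eq:bj}
b_j\leq C\bigl(N(x)+\log(1+h_{\XX}(x))\bigr).
\end{equation}

Let $Y\to\overline\XX$ be the Grassmann bundle of subspaces of $\HH$ of dimension $\dim W_j$. Let $\mathcal W$ be the tautological subbundle, and $\Delta_Y$ the preimage of $\Delta$. The pullback of $\nabla$ induces a morphism of vector bundles
\[
T_Y(-\log\Delta_Y)\to\operatorname{Hom}(\mathcal W,\HH/\mathcal W).
\]
At the point $y=(x,W_j)\in Y(K')$, it sends $\partial_iy$ to the $i$-th component of $\beta_j$. At a finite place $w\nmid6$ not above $S(x)$, the extension $K'/K$ is unramified and $x\in\XX(\OO_w)$. So Lemma~\ref{lem:taut} applies to $y$, with $S$ the union of $S(x)$ and a fixed finite set. Together with (H2) it gives
\[
b_j\leq C\bigl(N(x)+\log(1+h_Y(y))\bigr).
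\]

It remains to bound $h_Y(y)$. By Lemma~\ref{lem:slopes}~(1), by \eqref{eq:graded} with $\epsilon=1$, and by the induction hypothesis,
\[
-\adeg(W_j)=-\adeg(\FF_x)+\sum_{i<j}\adeg(W_i/W_{i+1})\leq C(N(x)+h_{\XX}(x)),
\]
where the sum is over $0\le i<j$. The line bundle $\det\mathcal W^\vee$ is relatively ample on $Y$, and its height at $y$ is $-\adeg(W_j)$. Hence $h_Y(y)\leq C(N(x)+h_{\XX}(x))$. This proves \eqref{eq:bj}.

Finally, sum \eqref{eq:graded} over $0\leq j<g$ with $\epsilon=c_0/2g$. Using Lemma~\ref{lem:slopes}~(1), \eqref{eq:bj} and \eqref{eq:hX}, we obtain
\[
\frac{c_0}{2}\,\eta(x)\leq C\left(N(x)+\log(1+\eta(x))+\log(2+\hat h(x))\right).
\]
The term $\log(1+\eta(x))$ can be absorbed in the left side. \qed

\section{Lower bounds for the canonical height of points and subvarieties}
In this section $[K':K]\leq D$, $A$ is an abelian variety of dimension $g\geq1$ over $K'$, and $L$ is a symmetric ample line bundle on $A$.

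\begin{Theorem}\label{thm:LS}
There is $c=c(K,\Bb,g,D)>0$ such that
\[
\hat h_L(P)\geq c\max\{1,\hF(A),N(A/K')\}
\]
for every $P\in A(K')$ which strongly generates $A$.
\end{Theorem}

We first compare the Faltings height with the height on $\MM$.

\begin{Lemma}\label{lem:faltings}
For principally polarized $Z$ of a fixed dimension, $\hF(Z)\leq Ch_{\MM}([Z])$.
\end{Lemma}

\begin{proof}
By \cite[V.2]{FC}, there are Siegel modular forms $f_0,\ldots,f_n$ over $\ZZ$, of level one and some weight $k$, which generate the $k$-th power of the Hodge line bundle on the compactified moduli stack. Hence $\max_i\|f_i(Z)\|_w=1$ at all finite places. On Siegel's fundamental domain, both $\det\operatorname{Im}\tau$ and $\max_i|f_i(\tau)|$ are bounded below by positive constants. So $\log\max_i\|f_i(Z)\|_w\geq-C$ at the infinite places. Therefore
\[
k\,\hF(Z)\leq h(f_0(Z):\cdots:f_n(Z))+C,
\]
and (H1) applies.
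\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:LS}]
We use Zarhin's trick \cite{Zar}. Let $K(L)$ be the kernel of $\phi_L:A\to A^\vee$. Choose an integral quaternion $\alpha\in M_4(\ZZ)$ whose norm is $-1$ modulo the exponent of $K(L)$, and put
\[
Z=(A^4\times A^4)/\{(z,\alpha z):z\in K(L)^4\}.
\]
The product polarization of $A^8$ descends to a principal polarization of $Z$, and $Z\simeq(A\times A^\vee)^4$. In particular $\hF(Z)=8\hF(A)$. The eight coordinate maps $\iota_j:A\to Z$ are injective, and $\iota_j^*\LL\equiv4L$.

Put $P_j=\iota_j(P)$. These points strongly generate $Z$. Indeed, a quotient of $Z$ of type (a) or (b) is nonzero on some $\iota_j(A)$, and the image of $\iota_j(A)$ is then a quotient of $A$ of the same type. Choosing a level structure, we get a strongly generating point $x$ of the space $\XX$ of \S\ref{sec:conductor}, for dimension $8g$ and $q=8$. The degree $[K_x:K]$ is bounded in terms of $g$ and $D$, and $\hat h(x)=32\,\hat h_L(P)$.

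Let $C_1$ be the constant of Theorem~\ref{thm:szpiro}. Proposition~\ref{prop:conductor} with $\epsilon=1/(2C_1)$ gives
\[
\eta(x)\leq\tfrac12\eta(x)+C(1+\hat h(x)).
\]
It follows that
\begin{equation}\label{eq:main}
\eta(x)+N(x)\leq C(1+\hat h(x)).
\end{equation}
By \eqref{eq:main}, \eqref{eq:hX} and (H3), only finitely many of our points $x$ have $\hat h(x)\leq1$. Each of them has $\hat h(x)>0$, again by (H3). So $\hat h(x)$ is bounded below by a positive constant, and \eqref{eq:main} improves to $\eta(x)+N(x)\leq C\hat h(x)$.

By Lemma~\ref{lem:faltings}, $\max\{1,\hF(A)\}\leq C\eta(x)$. It remains to see that $N(A/K')\leq N(x)+C$. No nontrivial automorphism of $Z$ fixes all the $P_j$. So an element of $\operatorname{Gal}(\Kb/K')$ fixing $x$ acts trivially on $Z[12]$. That is, $K'(Z[12])=K'(x)$. This extension of $K'$ is unramified at every $w\nmid6$ not above $S(x)$. By the criterion of N\'eron, Ogg and Shafarevich, $Z$ has good reduction at such $w$, and so does $A$.
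\end{proof}

\begin{Corollary}\label{cor:finite}
Given $g$, $D$ and $R$, the triples $(A,L,P)$ of Theorem~\ref{thm:LS} with $\hat h_L(P)\leq R$ form finitely many isomorphism classes over $\Kb$.
\end{Corollary}

\begin{proof}
By \eqref{eq:main}, \eqref{eq:hX} and (H3), only finitely many points $x$ occur. From $x$ we recover $A$ as the Zariski closure of $\ZZ P_1$ in $Z$. We also recover $P=P_1$ and the numerical class of $L$. This class contains finitely many symmetric line bundles.
\end{proof}

\begin{Corollary}\label{cor:szpiro}
If $K'=K$ in Theorem~\ref{thm:LS}, then
\[
\hF(A)\leq C\left(N(A/K)+\log(2+\hat h_L(P))\right).
\]
\end{Corollary}

\begin{proof}
In this case $K_x=K(Z[12])$. So $A$ has bad reduction at every place of $S(x)$. Now apply Theorem~\ref{thm:szpiro} and Lemma~\ref{lem:faltings}.
\end{proof}

Finally we turn to subvarieties. Here $\hat h_L(X)$ is the canonical height defined in \cite{MoCan}.

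\begin{Theorem}\label{thm:subvar}
There is $c=c(K,\Bb,g,D,\delta)>0$ with the following property. Let $X$ be a geometrically integral subvariety of $A$ with finite stabilizer and $\deg_LX\leq\delta$. If $X(\Kb)$ strongly generates $A$, then
\[
\hat h_L(X)\geq c\max\{1,\hF(A)\}.
\]
\end{Theorem}

\begin{proof}
We distinguish two cases.

\medskip
{\bf Case 1}: $X-X$ generates $A$. Over $\Qb$, the inequality in this case is the theorem of Gao, Ge and K\"uhne \cite[Theorem 1.2]{GGK}, with a constant depending only on $g$ and $\delta$. For the present formulation see \cite[Theorem 1.1]{LLY}. We transfer it to $K$ by specialization. The degree of $K'$ plays no role here, so we may enlarge $K'$. We also replace $L$ by $L^4$.

Spread out $A$, $L$, $X$ and the Zarhin variety $Z$, with a level structure, over a dense open set $T$ of $B'_{\QQ}$. Shrink $T$ so that Lemma~\ref{lem:metric} applies, and so that the fibers $X_t$ satisfy the hypotheses of the theorem of Gao, Ge and K\"uhne.

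By a theorem of Szachniewicz \cite{Sz}, $\Qb$ is existentially closed as a globally valued field. We apply it to $K'$ with the height $h/\nu_\infty$. It gives a sequence $t_j\in T(\Qb)$ which eventually leaves every proper closed subset and satisfies
\[
\nu_\infty\,h^{\mathrm{Weil}}(z(t_j))\longrightarrow h(z)\qquad\text{for all $n$ and all $z\in\PP^n(K')$.}
\]
In particular the $t_j$ have bounded Weil height. We claim that
\begin{equation}\label{eq:special}
\nu_\infty\,\hat h_{L_{t_j}}(X_{t_j})\longrightarrow\hat h_L(X).
\end{equation}

For a subvariety $V$, embedded by the sections of Lemma~\ref{lem:metric}, let $h_{\mathrm{Ch}}(V)$ be the height of its Chow form divided by $(\dim V+1)\deg_LV$. This differs by a bounded amount from the naive height of \cite[\S2]{MoCan} (cf. \cite{CM}). So \cite[Proposition 4.2.2]{MoCan} gives
\[
\hat h_L(X)=\lim_{k\to\infty}4^{-k}h_{\mathrm{Ch}}([2^k]X).
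\]
The same formula holds for $X_{t_j}$. By Lemma~\ref{lem:metric}~(1), whose proof is valid over $\Qb$, the error at step $k$ is $O(4^{-k})$ uniformly in $j$. For fixed $k$ and large $j$, the Chow form of $[2^k]X$ specializes to that of $[2^k]X_{t_j}$. This proves \eqref{eq:special}.

Faltings' comparison of heights \cite[V.4]{FC} gives
\[
8\hF(A_{t_j})=\hF(Z_{t_j})\geq C^{-1}h^{\mathrm{Weil}}([Z_{t_j}])-C,
\]
with $C$ depending only on $g$. Apply the inequality over $\Qb$ to $X_{t_j}$ and let $j\to\infty$. We obtain $\hat h_L(X)\geq c\,h_{\MM}([Z])$. Lemma~\ref{lem:faltings} finishes this case.

\medskip
{\bf Case 2}: the general case. Let $A_0$ be the abelian subvariety generated by $X-X$. It is the image of $X^{2g}$ under an alternating sum. So $\deg_LA_0$, and hence the exponent $m$ of $K(L|_{A_0})$, are bounded in terms of $g$ and $\delta$.

Let $\rho_0$ be $m$ times the orthogonal projector onto $A_0$. It is an endomorphism of $A$ defined over $K'$. Put $\rho_1=m-\rho_0$ and $A_1=\rho_1(A)$. Then $\rho_0^*L+\rho_1^*L\equiv m^2L$, and $A_0\cap A_1$ is killed by $m$. Hence
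\[
\hF(A)\leq\hF(A_0)+\hF(A_1)+C.
\]

The variety $X_0=\rho_0(X)$ is a translate of $[m]X$. So it has finite stabilizer and bounded degree, and $X_0-X_0$ generates $A_0$. The image $\rho_1(X)$ is a single point $P\in A_1(K')$, and $P$ strongly generates $A_1$. The isogeny $(\rho_0,\rho_1)$ maps $X$ onto $X_0\times\{P\}$. Therefore
\[
m^2\,\hat h_L(X)=\hat h_L(X_0)+\hat h_L(P).
\]
Indeed, over $\Qb$ this is the projection formula, and \eqref{eq:special} carries it over to $\Kb$. Now apply Case 1 to $X_0$ if $A_0\neq0$, and Theorem~\ref{thm:LS} to $P$ if $A_1\neq0$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Andre} Y. Andr\'e, Mumford--Tate groups of mixed Hodge structures and the theorem of the fixed part, Compositio Math. 82 (1992), 1--24.
\bibitem{Ber} D. Bertrand, Revisiting Manin's theorem of the kernel, Ann. Fac. Sci. Toulouse Math. 29 (2020).
\bibitem{BG} E. Bombieri and W. Gubler, Heights in Diophantine geometry, Cambridge University Press, 2006.
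\bibitem{BL} S. Bosch and W. L\"utkebohmert, Degenerating abelian varieties, Topology 30 (1991), 653--698.
\bibitem{Chai} C.-L. Chai, A note on Manin's theorem of the kernel, Amer. J. Math. 113 (1991), 387--389.
\bibitem{CM} H. Chen and A. Moriwaki, Arithmetic intersection theory over adelic curves, arXiv:2103.15646.
\bibitem{David} S. David, Minorations de hauteurs sur les vari\'et\'es ab\'eliennes, Bull. Soc. Math. France 121 (1993), 509--544.
\bibitem{DeHodge} P. Deligne, Th\'eorie de Hodge II, III, Publ. Math. IH\'ES 40 (1971), 5--57; 44 (1974), 5--77.
\bibitem{DeFin} P. Deligne, Un th\'eor\`eme de finitude pour la monodromie, in Discrete groups in geometry and analysis, Progr. Math. 67 (1987), 1--19.
\bibitem{FC} G. Faltings and C.-L. Chai, Degeneration of abelian varieties, Springer, 1990.
\bibitem{GGK} Z. Gao, T. Ge and L. K\"uhne, The uniform Mordell--Lang conjecture, arXiv:2105.15085.
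\bibitem{GG} Z. Gao and K. Gu, Uniformity in rational torsion and small points on abelian varieties, arXiv:2608.22285.
\bibitem{HS} M. Hindry and J. H. Silverman, The canonical height and integral points on elliptic curves, Invent. Math. 93 (1988), 419--450.
\bibitem{dJS} R. de Jong and F. Shokrieh, Faltings height and N\'eron--Tate height of a theta divisor, Compos. Math. 158 (2022), 1--32.
\bibitem{Kash} M. Kashiwara, A study of variation of mixed Hodge structure, Publ. RIMS 22 (1986), 991--1024.
\bibitem{Kaw} Y. Kawamata, Characterization of abelian varieties, Compositio Math. 43 (1981), 253--276.
\bibitem{Lang} S. Lang, Elliptic curves: Diophantine analysis, Springer, 1978.
\bibitem{LLY} A. Lin, F. Lu and J. W. Yap, Uniform height gaps in arbitrary characteristics, arXiv:2610.11905.
\bibitem{Looper} N. Looper, Arakelov--Green's functions for dynamical systems on projective varieties, preprint, 2024.
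\bibitem{LY} N. Looper and J. W. Yap, Uniform boundedness of small points on abelian varieties over function fields, arXiv:2603.23396.
\bibitem{McQ} M. McQuillan, Diophantine approximations and foliations, Publ. Math. IH\'ES 87 (1998), 121--174.
\bibitem{MoArht} A. Moriwaki, Arithmetic height functions over finitely generated fields, Invent. Math. 140 (2000), 101--142.
\bibitem{MoCan} A. Moriwaki, The canonical arithmetic height of subvarieties of an abelian variety over a finitely generated field, arXiv:math/9910090.
\bibitem{MoMod} A. Moriwaki, The modular height of an abelian variety and its finiteness property, arXiv:math/0310196.
\bibitem{Ray} M. Raynaud, Hauteurs et isog\'enies, Ast\'erisque 127 (1985), 199--234.
\bibitem{Sil} J. H. Silverman, Lower bounds for height functions, Duke Math. J. 51 (1984), 395--403.
\bibitem{SZ} J. Steenbrink and S. Zucker, Variation of mixed Hodge structure I, Invent. Math. 80 (1985), 489--542.
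\bibitem{Sz} M. Szachniewicz, Existential closedness of $\Qb$ as a globally valued field via Arakelov geometry, arXiv:2306.06275.
\bibitem{Zar} Yu. G. Zarhin, A finiteness theorem for unpolarized abelian varieties over number fields with prescribed places of bad reduction, Invent. Math. 79 (1985), 309--321.
\end{thebibliography}

\end{document}
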